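\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eop}{\hfill $\Box$\medskip}
\begin{document}

\begin{center}
{\Large \bf A central limit theorem for subcritical singular stochastic PDEs beyond variance blowup}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\footnotesize
Let $u^\eps$ solve a subcritical semilinear system whose noise is mollified at scale $\eps$ and is so rough that the variance of some renormalized tree diverges. We prove that, once the noise is multiplied by the right power of $\eps$, $u^\eps$ converges in law to the solution of a system driven by new white noises, one for each tree of critical degree. This mechanism was predicted by Hairer and had been established for individual equations. The theorem covers general systems, Gaussian and non-Gaussian noises, and in particular the $\Phi^4_d$ equation for $d\le 3$. The proof applies a bound on connected diagrams at every scale.
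\end{quote}

\section{Introduction}

A semilinear stochastic PDE on $\R^D$, put in integral form, is a system
\begin{equation}\label{eq:0}
u_l=w_l+\lambda\, G_l*\sum_{j=0}^Q f_{l,j}(x,u)\,\xi_j,\qquad l=1,\ldots,P .
\end{equation}
Here $\xi_0=1$, the fields $\xi_1,\ldots,\xi_Q$ are noises of regularity $\alpha<0$, and the kernel $G_l$ gains $\sigma_l>0$ derivatives. The function $w$ is smooth and bounded with all its derivatives. Derivatives of the unknown are treated as further components. Regularity refers to a scaling $(s_1,\ldots,s_D)$ of positive integers, which is $(2,1,\ldots,1)$ for the heat equation. We write $\mu x=(\mu^{s_i}x_i)_i$, $|x|=\max|x_i|^{1/s_i}$, $|k|=\sum s_ik_i$ for the order of $\partial^k$, and $\fs=\sum s_i$. White noise then has regularity $-\fs/2$.

The Picard iterates of (\ref{eq:0}) are indexed by {\em trees}. These are finite rooted trees $\tau$, with $\#\tau$ vertices, in which each vertex $v$ has labels $l(v)\in\{1,\ldots,P\}$ and $j(v)\in\{0,\ldots,Q\}$. We call $v$ a {\em noise} if $j(v)\neq0$. Let $\Upsilon_v$ be the function $f_{l(v),j(v)}$, differentiated once in $u_{l(v')}$ for each child $v'$ of $v$. We keep only the trees in which no $\Upsilon_v$ vanishes identically. This class is stable under passing to connected subgraphs, which we call subtrees. With $\alpha_0=0$ and $\alpha_j=\alpha$ for $j\ge1$, the {\em degree} of $\tau$ is
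$$|\tau|=\sum_v\alpha_{j(v)}+\sum_{v\ne{\rm root}}\sigma_{l(v)} .$$

For a subcritical equation there are two regimes.

-- If every tree with at least two noises has degree $>-\fs/2$, the divergences are those of expectations, and counterterms remove them. General theories are available \cite{Hai14,BHZ19,BCCH21,CH16,HS24,Duc21}.

-- If such a tree has degree $\le-\fs/2$, its variance may diverge, and deterministic counterterms cannot cure this. The first example was the L\'evy area of fractional Brownian motion with Hurst index $H\le1/4$ \cite{CQ02}.

Unterberger \cite{Unt08} showed that for $H<1/4$ the rescaled L\'evy area tends to a Brownian motion independent of the path. His argument is that the divergent part of each connected diagram comes from the diagonal and is proportional to the length of the interval. After rescaling, only the diagram with two vertices remains.

Hairer \cite{Hai25} obtained the corresponding limits for differential equations driven by fractional noise and for the KPZ equation. In the introduction of that paper he proposed a general rule. Let $\alpha$ be the regularity at which the smallest degree of a tree with at least two noises equals $-\fs/2$, and assume that the equation is subcritical there. Mollify at scale $\eps$ a self-similar noise of exponent $\beta<\alpha$, and multiply it by $\eps^{\alpha-\beta}$. The solutions should then converge to those of an equation driven by white noise. He singled out $\Phi^4_d$, $d<4$, as a case where this should occur.

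Later results concern particular equations. They treat KPZ at weak coupling \cite{GT25}, the generalized parabolic Anderson model in dimension two \cite{GH26}, the multiplicative heat equation in dimension one \cite{DG26}, the approximation error for KPZ \cite{GHS26}, and two dispersive equations \cite{LLOT25,LLLOT26}. To our knowledge no general statement has been proved. The purpose of this paper is to prove one.

\medskip

The $\Phi^4_d$ equation shows what happens. Its worst tree is the Wick cube of $G*\xi$. Cut $G$ off at a distance of order $\eps$. The $m$-th cumulant of the cube is then a sum of connected diagrams whose $m$ vertices cluster at distances of order $\eps$. At the critical degree each diagram is $O(\eps^{\fs(m/2-1)})$, so the limit is a white noise, as in \cite{Unt08}. The difficulty is that the solution also depends on the larger trees built on this one. The general bounds quoted above exclude them, and their limits have to be identified.

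\medskip

Our hypotheses are the following.

\begin{itemize}
\item[(K)] $G_l=\sum_{n\ge0}G_{l,n}$, where $G_{l,0}\in C_c^\infty$, and $G_{l,n}(x)=2^{n(\fs-\sigma_l)}g_l(2^nx)$ for $n\ge1$, with $g_l\in C_c^\infty(B(0,1))$. The system is {\em causal} if all $G_{l,n}$ vanish for $x_1<0$.

\item[(S)] ({\em Subcriticality.}) There are $a_l\ge0$ and $\delta>0$ such that each $f_{l,j}$ is a finite sum of terms $g(x,u')\prod u_i^{m_i}$ with
$$\textstyle\sum_i m_ia_i+\delta\le\alpha_j+\sigma_l+a_l.$$
Here $u'$ collects the components with $a_i=0$, and $g$ is smooth and vanishes for $x$ outside a fixed compact set.

\item[(V)] Every tree with at least two noises has degree $\ge-\fs/2$. Those of degree $-\fs/2$ are called {\em critical}. No proper subtree of a critical tree is critical.

\item[(N)] Fix $\rho\in C_c^\infty$ with integral $1$, let $\rho_\eps(x)=\eps^{-\fs}\rho(x/\eps)$, and take $\eps=2^{-N}$. The noise $\xi^\eps$ is of one of two kinds.

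(N1) $\xi_j^\eps=\eps^{\alpha-\beta}\rho_\eps*\zeta_j$, with $\beta<\min(\alpha,-\fs/2)$. The $\zeta_j$ are independent centred stationary Gaussian fields. Their spectral densities are homogeneous of degree $-2\beta-\fs$, and smooth and positive away from $0$.

(N2) $\xi_j^\eps(x)=\eps^\alpha(\partial^{k_j}\tilde\eta_j)(x/\eps)$, with $\beta:=-\fs/2-\min|k_j|<\alpha$. The field $\tilde\eta$ is smooth, centred and stationary, has a finite range of dependence, and its derivatives have moments of all orders.
\end{itemize}

In both cases $\xi^\eps$ has the law of $\eps^\alpha\eta(\cdot/\eps)$ for a fixed smooth field $\eta$. Hypothesis (K) holds for the heat kernel, the Newtonian kernel and the Heaviside function, multiplied by a cutoff equal to $1$ on a large ball.

To a tree with at least two noises we attach a {\em counterterm}, acting on functions $c=(c_v)_{v\in\tau}$ by
$$C^\tau[c]=\sum_{|k|\le-|\tau|}C^\tau_k\prod_v\partial^{k_v}c_v,\qquad |k|=\sum_v|k_v| .$$
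Let $\sum^{(l)}_\tau$ denote a sum over isomorphism classes of trees with $l({\rm root})=l$, and put $\lambda_\tau=\lambda^{\#\tau}/|{\rm Aut}\,\tau|$. We compare the renormalized equation
\begin{equation}\label{eq:ren}
u_l=w_l+G_l*\Big(\lambda\sum_jf_{l,j}(x,u)\xi_j^\eps+{\sum_\tau}^{(l)}\lambda_\tau C^\tau[\Upsilon(u)]\Big)
\end{equation}
with an equation driven by mollified white noises $W_\tau$,
\begin{equation}\label{eq:white}
u_l=w_l+G_l*\Big(\lambda f_{l,0}(x,u)+{\sum_{\tau\ {\rm critical}}}^{\!\!\!(l)}\lambda_\tau\,(\rho_\eps*W_\tau)\prod_v\Upsilon_v(u)+{\sum_\tau}^{(l)}\lambda_\tau\bar C^\tau[\Upsilon(u)]\Big).
\end{equation}
Let ${\cal C}^{-a}$ be the product of the H\"older--Besov spaces of exponents $-a_l$, with $L^\infty$ in the components where $a_l=0$.

\medskip

\noindent{\bf Theorem A.} {\it Assume (K), (S), (V), (N). There exist deterministic constants $C^\tau_k(\eps)$ and $\bar C^\tau_k(\eps)$, and jointly Gaussian white noises $W=(W_\tau)_{\tau\ {\rm critical}}$ with covariance $\Sigma^{\tau\tau'}\delta(x-y)$ given by (\ref{eq:Sigma}). There exist also an open set $\Lambda\ni0$ and distributions $u_\lambda$, $\lambda\in\Lambda$, determined by $W$, such that the following holds.

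(i) On the event $\{\lambda\in\Lambda\}$, equation (\ref{eq:white}) has smooth solutions which converge to $u_\lambda$ in ${\cal C}^{-a}$, in probability, as $\eps\to0$.

(ii) The noises $\xi^\eps$ and $W$ can be realized on one probability space so that, almost surely and for every $\lambda\in\Lambda$, equation (\ref{eq:ren}) has for small $\eps$ a smooth solution $u^\eps$, and $u^\eps\to u_\lambda$ in ${\cal C}^{-a}$.

(iii) In case (N1) this convergence in law holds jointly with $\zeta$, and $W$ is independent of $\zeta$.

(iv) If the system is causal, $\Lambda$ may be taken to be the set of all $\lambda$ for which the limiting equation has a solution in the sense of Definition \ref{def:sol}. That solution is unique.}

\medskip

Thus the original noise disappears, and each critical tree leaves a white noise multiplied by its elementary differential $\prod_v\Upsilon_v$. At the end of Section 2 we check the hypotheses and show that $\Sigma>0$ for $\Phi^4_d$, $d\le3$, and for the generalized Anderson equation on $\R^3$.

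The scope of the theorem is limited in three ways. First, the coefficients are switched on smoothly in a bounded region. We do not treat rough initial data, boundary conditions, or criteria for global existence. Second, the logarithmic case $\beta=\alpha$ and time-independent noises in evolution equations are not covered. Third, the last sentence of (V) is a condition not stated in \cite{Hai25}. It rules out, for instance, triangular systems in which a power of the new noise, integrated once, is again critical.

The effective force used below, and the fixed point for its remainder, come from the renormalization group approach of Kupiainen \cite{Kup16} and Duch \cite{Duc21,Duc22}. See \cite{CF24} for non-polynomial equations. The stochastic estimates are different. We apply the connected-diagram argument of \cite{Unt08} to the contribution of each scale separately. This gives a square-root gain, much as in stochastic sewing \cite{Le20}. It also gives a formula, (\ref{eq:main}), that expresses every non-critical tree with at least two noises through smaller trees. The same formula identifies the limit.

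Section 1 contains the stochastic estimates, Section 2 the proof of Theorem A, and the Appendix the deterministic solution theory.

We shall use the diagram formula \cite[Chapter 7]{PT11}. Consider multiple Wiener integrals with symmetric kernels $h_1,\ldots,h_m$. Their joint cumulant is the sum of the full contractions of $h_1\otimes\cdots\otimes h_m$ over all pairings of the arguments that connect the $m$ kernels and never pair two arguments of the same kernel.

\section{Moments of the renormalized trees}

Subsection 1.1 defines the trees at each scale. Subsection 1.2 gives the basic estimates and fixes the counterterms. Uniform bounds are proved in subsection 1.3, and the critical trees are studied in subsection 1.4.

\subsection{Definitions and tree combinatorics}

By (S), for each vertex $v$ of a tree the number
\begin{equation}\label{eq:ev}
e_v=\alpha_{j(v)}+\sigma_{l(v)}+a_{l(v)}-\delta-\sum_{v'\ {\rm child\ of}\ v}a_{l(v')}
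\end{equation}
is non-negative. If the root has label $l$, then
\begin{equation}\label{eq:count}
\sum_ve_v=|\tau|+\sigma_l+a_l-\delta\,\#\tau .
\end{equation}
Put $\omega=1+\max_l(\sigma_l+a_l)$ and fix an integer $K\ge2\omega/\delta$. Trees with more than $K$ vertices have positive degree, so they carry no counterterm. From now on $\#\tau\le K$.

\begin{Definition}
The {\em bare operators} $B^\tau$ come in two families.

In the first family, $B^\tau[c]=\xi^\eps_jc$ if $\tau$ is a single vertex with label $j$, and $B^\tau=C^\tau$ if $\tau$ has at least two noises.

In the second family, $B^\tau[c]=c$ if $\tau$ is a single vertex with $j=0$, and $B^\tau=\bar C^\tau$ if $\tau$ has at least two noises. If $\tau$ is critical we add $(\rho_\eps*W_\tau)\prod_vc_v$ to $B^\tau[c]$.

All other $B^\tau$ are zero.
\end{Definition}

Both (\ref{eq:ren}) and (\ref{eq:white}) now read $u_l=w_l+G_l*\sum^{(l)}_\tau\lambda_\tau B^\tau[\Upsilon(u)]$. We treat the two families together and write $C^\tau$ for the counterterm of either. Until subsection 1.4 the covariance of $W$ is arbitrary, provided that isomorphic trees have the same $W_\tau$.

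Given families $A,T$ of multilinear maps indexed by trees, and kernels $H=(H_l)$, define
$$(A\star_HT)^\tau[c]=\sum_{\tau_0}A^{\tau_0}\Big[\Big(c_v\prod_{v'}H_{l(v')}*T^{\tau_{v'}}[c]\Big)_{v\in\tau_0}\Big].$$
The sum runs over the subtrees $\tau_0$ containing the root. The product runs over the children $v'\notin\tau_0$ of $v$, and $\tau_{v'}$ consists of $v'$ and its descendants.

\begin{Definition}
Let $G_{>n}=\sum_{m>n}G_m$ for $n\ge0$. Define $T_n^\tau$ by induction on $\#\tau$ through $T_n=B\star_{G_{>n}}T_n$. The {\em effective force} at scale $n$ is
$$F_{n,l}(\varphi)={\sum_\tau}^{(l)}\lambda_\tau T_n^\tau[\Upsilon(\varphi)].$$
\end{Definition}

Equivalently, $T_n^\tau$ is a sum over all ways of cutting edges of $\tau$, in which cut edges carry $G_{>n}$ and the remaining components carry $B$. For smooth $c$, the function $T^\tau_n[c]$ is smooth. Its value at $x$ depends only on $c$ and the noise in $B(x,K2^{-n})$, and is a polynomial of degree at most $K$ in the noise. The law of $T_n^\tau$ is translation invariant. We call any random multilinear map with these properties {\em local at scale $n$}.

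\begin{Lemma}\label{lem:rec}
One has
\begin{equation}\label{eq:rec}
T_n=T_{n+1}\star_{G_{n+1}}T_n .
\end{equation}
For any family satisfying (\ref{eq:rec}) and compatible with tree isomorphisms, the Taylor expansion in $\lambda$ of $F_{n+1}(\varphi+G_{n+1}*F_n(\varphi))-F_n(\varphi)$ vanishes up to order $K$.
\end{Lemma}

{\bf Proof.} Write $G_{>n}=G_{n+1}+G_{>n+1}$ on each cut edge. Let $\tau_0$ be the component of the root once the edges carrying $G_{n+1}$ are removed. Summing first with $\tau_0$ fixed gives (\ref{eq:rec}).

For the second claim, replace the sum over isomorphism classes by a sum over trees on the vertex set $\{1,\ldots,m\}$, with weight $\lambda^m/m!$. Expand each $\Upsilon_v(\varphi+h)$ in powers of $h=G_{n+1}*F_n(\varphi)$. This attaches to $v$ an unordered set of branches and differentiates $\Upsilon_v$ once for each branch. By the product rule for exponential generating series, each numbered pair $(\tau,\tau_0)$ arises with weight $\lambda^{\#\tau}/(\#\tau)!$. Now apply (\ref{eq:rec}). This is the usual composition law for Butcher series \cite[Section III.1]{HLW06}. \eop

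\subsection{Preliminary estimates and general scheme}

Fix a large integer $r\ge(K+1)\fs$ and put
$$\|c\|_n=\max_{|k|\le r}2^{-n|k|}\sup|\partial^kc| .$$
Let ${\cal B}_n(x)$ be the set of functions $\psi$ supported in $B(x,2^{-n})$ with $\|\psi\|_n\le2^{n\fs}$. For a random multilinear map $T$, let
$$\|T\|_{n,p}=\sup\big\{\|\la T[c],\psi\ra\|_{L^p}:\ \|c_v\|_n\le1,\ x\in\R^D,\ \psi\in{\cal B}_n(x)\big\},$$
where $c$ and $\psi$ are deterministic and smooth. The exponent $p$ is always an even integer. Implicit constants may depend on $p$, but not on $n,m,N$.

A partition of unity shows that, for $m\le n$, each $\psi\in{\cal B}_m(x)$ decomposes as
\begin{equation}\label{eq:split}
\psi=C\,2^{-(n-m)\fs}\sum_y\psi_y,\qquad\psi_y\in{\cal B}_n(y),
\end{equation}
where $y$ runs over $O(2^{(n-m)\fs})$ points of a lattice of mesh comparable to $2^{-n}$.

The next lemma holds for either noise, $\xi^\eps$ or $\rho_\eps*W$. Its Gaussian case is a version of the diagram estimates of \cite{BM83,Arc94}.

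\begin{Lemma}[connected diagrams]\label{lem:cum}
Let $n\le N$, and let $y$ run over a lattice of mesh comparable to $2^{-n}$. Let $X^1_y,\ldots,X^q_y$, $q\ge2$, be polynomials of degree at most $K$ in the noise on $B(y,M2^{-n})$, with $M$ fixed and $\|X^i_y\|_{L^q}\le1$. Then their joint cumulants satisfy
\begin{equation}\label{eq:cum}
\sup_{y_1}\sum_{y_2,\ldots,y_q}|{\rm Cum}(X^1_{y_1},\ldots,X^q_{y_q})|\lesssim1 .
\end{equation}
If such variables $X_y$ are centred and $S$ is a finite set, then
\begin{equation}\label{eq:ros}
\Big\|\sum_{y\in S}X_y\Big\|_{L^p}\lesssim(\#S)^{1/2}\max_y\|X_y\|_{L^p}.
\end{equation}
Finally, for $\psi\in{\cal B}_n(x)$,
\begin{equation}\label{eq:lin}
\|\la\xi^\eps_j,\psi\ra\|_{L^p}\lesssim2^{-n\alpha}\,2^{-(\alpha-\beta)(N-n)} .
\end{equation}
\end{Lemma}

{\bf Proof.} For a noise of finite range, the cumulant vanishes unless all the $y_i$ lie within $O(2^{-n})$ of $y_1$. Then (\ref{eq:cum}) follows from H\"older's inequality.

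In case (N1), rescale so that $2^{-n}=1$. The variable $X^i_y$ is a polynomial in the Gaussian space ${\cal H}_y$ generated by $\zeta$ on a ball of fixed radius around $y$. Let $\Pi_y$ be the projection onto ${\cal H}_y$. For $h$ supported in that ball, split $\int|\hat h|^2$ at a small radius $\theta$. This gives
$$\|h\|_{L^2}^2\le C\theta^{\fs}\|h\|_{L^1}^2+C_\theta\,\E\zeta_j(h)^2,$$
and hence $\|h\|_{L^1}^2\lesssim\E\zeta_j(h)^2$. Away from the origin, the covariance of $\zeta_j$ is $O(|x|^{2\beta})$. Therefore
$$\|\Pi_y\Pi_{y'}\|\lesssim(1+|y-y'|)^{2\beta},$$
which is summable since $2\beta<-\fs$.

Expand each $X^i_y$ in Wiener chaoses. The kernels have bounded norms and lie in tensor powers of ${\cal H}_y$. In a connected pairing, choose a spanning tree and insert $\Pi_{y}\Pi_{y'}$ on each of its edges; the contraction is unchanged. By the Cauchy--Schwarz inequality, the contraction is at most a constant times the product of the norms of these operators. Summing from the leaves of the spanning tree gives (\ref{eq:cum}).

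The $p$-th moment in (\ref{eq:ros}) is a sum over partitions of $\{1,\ldots,p\}$ without singletons. There are at most $p/2$ blocks, and each contributes a factor $O(\#S)$ by (\ref{eq:cum}).

In case (N1), the bound (\ref{eq:lin}) follows from self-similarity, for $r$ large enough. In case (N2), integrate by parts and apply (\ref{eq:split}) and (\ref{eq:ros}) to $\tilde\eta$ at scale $\eps$. \eop

Let $D$ be local at scale $n$ and attached to the tree $\tau$. Its mean $\E D$ commutes with translations. For polynomial arguments $c$ it follows that
$$\E D[c]=\sum_kd_k\prod_v\partial^{k_v}c_v,\qquad d_k=\E D\big[(x^{k_v}/k_v!)_v\big](0).$$
Put $\ell=\max(\lfloor-|\tau|\rfloor,-1)$, so that $|\tau|+\ell+1>0$. Define, for all smooth $c$,
$$\Loc\,\E D[c]=\sum_{|k|\le\ell}d_k\prod_v\partial^{k_v}c_v .$$

\begin{Lemma}[change of scale]\label{lem:scale}
Let $\tau$ have at least two noises, and let $0\le m\le n\le N$. Then
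\begin{align}
\|D-\E D\|_{m,p}&\lesssim2^{-(n-m)\fs/2}\|D\|_{n,p},\label{eq:a}\\
|d_k|&\lesssim2^{-n|k|}\|D\|_{n,p}\qquad(|k|\le\ell),\label{eq:b}\\
\|(1-\Loc)\E D\|_{m,p}&\lesssim2^{-(n-m)(\ell+1)}\|D\|_{n,p}.\label{eq:c}
\end{align}
\end{Lemma}

{\bf Proof.} Since $\|c\|_n\le\|c\|_m$, the bound (\ref{eq:a}) follows from (\ref{eq:split}) and (\ref{eq:ros}).

By locality, the arguments of $D$ may be cut off outside a ball of radius $O(2^{-n})$ around the support of the test function. The monomial $x^{k_v}$, cut off near $0$, has norm $O(2^{-n|k_v|})$. The function $\E D[(x^{k_v})_v]$ is a polynomial of bounded degree, so its value at $0$ is controlled by its integrals against ${\cal B}_n(0)$. This proves (\ref{eq:b}).

Consequently $(1-\Loc)\E D$ obeys the same bound at scale $n$ as $D$. It vanishes on tuples of monomials, centred at any point, of total degree at most $\ell$. Use (\ref{eq:split}), and near each $y$ expand every $c_v$ to order $\ell$. If $\|c_v\|_m\le1$, the term of order $k_v$ has norm $O(2^{-(n-m)|k_v|})$ at scale $n$ near $y$. The remainder has norm $O(2^{-(n-m)(\ell+1)})$. Every term that does not vanish therefore gains the factor in (\ref{eq:c}). \eop

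We can now fix the counterterms. For $\tau$ with at least two noises, put
$$D_n^\tau=T_n^\tau-T_{n+1}^\tau\quad(0\le n<N),\qquad D_N^\tau=T_N^\tau-C^\tau .$$
These maps do not involve $C^\tau$, but only the counterterms of proper subtrees. We may thus define by induction
\begin{equation}\label{eq:ct}
C^\tau=-\sum_{n=0}^N\Loc\,\E D_n^\tau .
\end{equation}
This choice is compatible with tree isomorphisms. Since $T^\tau_m=C^\tau+\sum_{n=m}^ND^\tau_n$, we get for $m\le N$
\begin{equation}\label{eq:main}
T_m^\tau=\sum_{n=m}^N\big(D_n^\tau-\E D_n^\tau\big)+\sum_{n=m}^N(1-\Loc)\E D_n^\tau-\sum_{n<m}\Loc\,\E D_n^\tau .
\end{equation}

\subsection{Uniform bounds}

By (V), each tree belongs to exactly one of four types:
\begin{itemize}
\item type 0: it has no noise;
\item type 1: it has a noise, and neither it nor any of its subtrees is critical;
\item type 2: it is critical;
\item type 3: it has a critical proper subtree.
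\end{itemize}

\begin{Theorem}\label{th:bounds}
There are $\kappa>0$ and $A<\infty$ such that, for both families and all $n,N,p$,
\begin{equation}\label{eq:all}
\|T_n^\tau\|_{n,p}\lesssim(1+n)^A2^{-n|\tau|}.
\end{equation}
For $n\le N$, the factor $(1+n)^A$ may be replaced by $1$ for types 0 and 2, and by $2^{-\kappa(N-n)}$ for type 1. If $\tau$ has at least two noises and $n\le N$, then
\begin{equation}\label{eq:D}
\|D_n^\tau\|_{n,p}\lesssim\Gamma_n2^{-n|\tau|},\qquad
\Gamma_n=\begin{cases}2^{-\kappa(N-n)}&\text{for types 1 and 2,}\\(1+n)^A&\text{for type 3.}\end{cases}
\end{equation}
\end{Theorem}

{\bf Proof.} Choose $\kappa\le\alpha-\beta$ smaller than all the numbers $|\tau|+\ell+1$, and smaller than $|\tau|+\fs/2$ for all non-critical $\tau$ with at least two noises. We argue by induction on $\#\tau$, for all $p$ at once. The value of $A$ may grow at each step.

\smallskip
{\em Step 1: at most one noise.} No counterterm occurs. Convolution with $G_{l,>n}$ multiplies $\|\cdot\|_n$ by $O(2^{-n\sigma_l})$ and enlarges supports by at most $2^{-n}$. This settles type 0.

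Suppose there is one noise. In the second family $T^\tau_n=0$. In the first, $\la T_n^\tau[c],\psi\ra=\la\xi^\eps_j,\tilde\psi\ra$, where $\tilde\psi$ is supported in a ball of radius $O(2^{-n})$ and $\|\tilde\psi\|_n\lesssim2^{n\fs}2^{-n(|\tau|-\alpha)}$. For $n\le N$, apply (\ref{eq:lin}). The case $n>N$ is treated in Step 3.

\smallskip
{\em Step 2: the bound (\ref{eq:D}) for $n<N$.} By (\ref{eq:rec}), $D_n^\tau$ is the sum over $\tau_0\ne\tau$ of the terms
$$T_{n+1}^{\tau_0}[(c_vh_v)_v],\qquad h_v=\prod_{v'}G_{l(v'),n+1}*T_n^{\tau_{v'}}[c].$$
Each derivative of $G_{l,n+1}$ is a multiple of a test function at scale $n$. Hence, for {\em every} $k$,
$$2^{-n|k|}\|\partial^kh_v(x)\|_{L^p}\lesssim\prod_{v'}2^{-n\sigma_{l(v')}}\|T_n^{\tau_{v'}}\|_{n,p'}$$
for some $p'$. Cut $h_v$ off near the support of $\psi$, and expand it in a Fourier series on a box of size $O(2^{-n})$. The coefficients decay faster than any power in every $L^p$. The basis functions are deterministic, and their norms $\|\cdot\|_n$ grow polynomially.

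H\"older's inequality therefore bounds the term by the product of the inductive bounds for $\tau_0$ and the $\tau_{v'}$, times $\prod2^{-n\sigma_{l(v')}}$. The degrees add up to $|\tau|$. If $\tau$ has type 1 or 2, all these subtrees have type 0 or 1, and at least one has type 1. This gives the factor $\Gamma_n$.

\smallskip
{\em Step 3: scales $n\ge N$.} Use the description of $T_n^\tau$ by cuts, and estimate each term pointwise in $L^p$. A cut edge gives $2^{-n\sigma_l}$ and a derivative $\partial^k$ costs $2^{n|k|}$. At most $K\fs/2\le r$ derivatives fall on any $c_v$. A noise $\xi_j^\eps$ gives $2^{-N\alpha}\le2^{-n\alpha}$, and $\rho_\eps*W_{\tau'}$ gives $2^{N\fs/2}\le2^{-n|\tau'|}$.

If (\ref{eq:D}) is known for a tree $\tau'$, then (\ref{eq:b}) and (\ref{eq:ct}) give
$$|C_k^{\tau'}|\,2^{n|k|}\lesssim2^{-n|\tau'|}\sum_{i=0}^N\Gamma_i ,$$
because $|\tau'|+|k|\le0$. The last sum is bounded for types 1 and 2, and is $O((1+N)^{A+1})$ for type 3. Applying this to the proper subtrees proves (\ref{eq:D}) for $n=N$. Applying it next to $\tau$ as well proves (\ref{eq:all}) for $n\ge N$.

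\smallskip
{\em Step 4: scales $m\le N$.} Insert Lemma \ref{lem:scale} and (\ref{eq:D}) in (\ref{eq:main}):
\begin{equation}\label{eq:sum}
2^{m|\tau|}\|T_m^\tau\|_{m,p}\lesssim\sum_{n=m}^N\Gamma_n\Big(2^{-(n-m)(|\tau|+\fs/2)}+2^{-(n-m)(|\tau|+\ell+1)}\Big)+\sum_{n<m}\Gamma_n .
\end{equation}
For type 1 the right-hand side is $O(2^{-\kappa(N-m)})$, by the choice of $\kappa$. For type 3 both exponentials decay, and it is $O((1+m)^{A+1})$. For type 2 the first exponential equals $1$, but $\sum_{n\le N}\Gamma_n$ is bounded. \eop

\subsection{Asymptotic behaviour of the critical trees}

For a critical tree, the sum (\ref{eq:sum}) is dominated by the scales close to $\eps$. These scales produce the new noise. In this subsection we consider the first family. For $\tau$ critical and $0\le L\le N$, define the stationary field
$$X^\tau_{N,L}(x)=\eps^{\fs/2}\big(T^\tau_{N-L}[1]-\E T^\tau_{N-L}[1]\big)(\eps x),$$
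where $[1]$ means that every $c_v$ equals $1$. We regard it as a function of $\eta=\eps^{-\alpha}\xi^\eps(\eps\,\cdot)$.

\begin{Theorem}\label{th:clt}
For fixed $L$, $X^\tau_{N,L}$ converges to a field $X^\tau_L$ as $N\to\infty$, and the limit
\begin{equation}\label{eq:Sigma}
\Sigma^{\tau\tau'}=\lim_{L\to\infty}\int\E\big[X_L^\tau(0)X_L^{\tau'}(x)\big]\,dx
\end{equation}
exists. Let $W$ be white noises with this covariance. Then
$$\la T_m^\tau[c],\psi\ra\longrightarrow W_\tau\Big(\psi\prod_vc_v\Big)$$
in law, jointly for finitely many critical $\tau$, scales $m$, and smooth $c,\psi$. In case (N1) this holds jointly with $\zeta$, and $W$ is independent of $\zeta$.
\end{Theorem}

{\bf Proof.} Put $\hat C_k^{\tau'}=2^{N(|\tau'|+|k|)}C_k^{\tau'}$ for a proper subtree $\tau'$ of $\tau$ with at least two noises; such a subtree has type 1. Write (\ref{eq:ct}) as a sum over $i=N-n$. By (K) and scaling, the $i$-th term of $\hat C_k^{\tau'}$ is a polynomial, independent of $N$, in the constants $\hat C$ of smaller trees. By (\ref{eq:b}) and (\ref{eq:D}) it is $O(2^{-\kappa i})$. By induction and dominated convergence, all these constants converge as $N\to\infty$.

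By scaling again, $X^\tau_{N,L}$ is a finite linear combination of fixed stationary local polynomials in $\eta$, whose coefficients are polynomials in the $\hat C$. Hence it converges to a field $X^\tau_L$ of the same form. By (\ref{eq:cum}), the covariances of such fields are integrable.

Fix $m,c,\psi$ and put $\Phi=\psi\prod_vc_v$. The two deterministic sums in (\ref{eq:main}) tend to $0$, since their terms carry the factor $2^{-\kappa(N-n)}$ and are summable without it. In the first sum, the terms with $n<N-L$ contribute $O(2^{-\kappa L})$ in $L^2$, by (\ref{eq:a}) and (\ref{eq:D}). The remaining terms add up to $\la(T^\tau_{N-L}-\E T^\tau_{N-L})[c],\psi\ra$.

Split $\psi$ at scale $n=N-L$ as in (\ref{eq:split}). Near each $y$, the function $c_v-c_v(y)$ has norm $O(2^{-n})$ at scale $n$. By Theorem \ref{th:bounds} and (\ref{eq:ros}), we may therefore move the factors $c_v$ into the test function, at a cost $O(2^{-n})$ in $L^2$. We obtain
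\begin{equation}\label{eq:Y}
\limsup_{N\to\infty}\big\|\la T_m^\tau[c],\psi\ra-Y_L\big\|_{L^2}\lesssim2^{-\kappa L},\qquad
Y_L=\eps^{\fs/2}\int\Phi(\eps x)X_L^\tau(x)\,dx .
\end{equation}

Now $Y_L$ is $\eps^{\fs/2}$ times a sum of $O(\eps^{-\fs})$ centred local polynomials with bounded moments. By (\ref{eq:cum}), a joint cumulant of $q$ variables of this form is $O(\eps^{\fs(q/2-1)})$. It tends to $0$ for $q\ge3$. For $q=2$, dominated convergence gives the limit $\Sigma_L^{\tau\tau'}\int\Phi\Phi'$, where $\Sigma_L^{\tau\tau'}$ is the integral in (\ref{eq:Sigma}). So the $Y_L$ are asymptotically jointly Gaussian. By (\ref{eq:Y}) and the uniform bound on $\la T_m^\tau[c],\psi\ra$ in $L^2$, the sequence $\Sigma_L$ is Cauchy. Letting $L\to\infty$ proves the convergence in law.

It remains to prove independence in case (N1). Let $h$ be supported in a ball of radius $O(\eps)$. After rescaling, the inequality in the proof of Lemma \ref{lem:cum} reads $\|h\|_{L^1}\lesssim\eps^{-\beta}\|\zeta_j(h)\|_{L^2}$. For a fixed $\phi\in C_c^\infty$ we have $|\E\zeta_j(h)\zeta_j(\phi)|\lesssim\|h\|_{L^1}$. So the projection of $\zeta_j(\phi)$ onto the noise in such a ball has norm $O(\eps^{-\beta})$.

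Consider a joint cumulant of $q\ge1$ variables $Y_L$ and $q'\ge1$ variables $\zeta_j(\phi)$. In a connected pairing the latter are leaves, so the former are connected among themselves. The cumulant is therefore $O(\eps^{\fs q/2-\fs-\beta q'})$. This tends to $0$ because $-\beta>\fs/2$. \eop

\section{Convergence in law of the rescaled solutions}

From now on $W$ has the covariance (\ref{eq:Sigma}). We first prove that the two families of trees have the same limit. Theorem A then follows from the continuity of the solution map.

\begin{Definition}\label{def:E}
Fix an integer $r'$ much larger than $r$. Consider families $T=(T_n^\tau)$ of multilinear maps with values in distributions, compatible with tree isomorphisms, such that $\la T_n^\tau[c],\psi\ra$ depends only on $c$ within distance $K2^{-n}$ of the support of $\psi$. Put
$${\cal N}_{n,R}(T_n^\tau)=\sup\big\{|\la T_n^\tau[c],\psi\ra|:\ \|c_v\|_n\le1,\ |x|\le R,\ \psi\in{\cal B}_n(x)\big\},$$
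where the norms are now defined with $r'$ in place of $r$. Let $\fE$ be the Fr\'echet space of those families for which the seminorms
$$\|T\|_R=\sup_{n,\tau}2^{n(|\tau|-\delta/2)}{\cal N}_{n,R}(T_n^\tau)$$
are finite. Let $\fE_0$ be the closed subset defined by (\ref{eq:rec}).
\end{Definition}

\begin{Theorem}\label{th:model}
There is a measurable function ${\bf T}(W)$ with values in $\fE_0$ such that the second family converges to ${\bf T}(W)$ in probability, and the first family converges to ${\bf T}(W)$ in law. In case (N1) the latter convergence holds jointly with $\zeta$, and $W$ is independent of $\zeta$.
\end{Theorem}

\begin{Lemma}\label{lem:tight}
Both families are tight in $\fE$, and their seminorms are bounded in every $L^p$, uniformly in $N$.
\end{Lemma}

{\bf Proof.} Define ${\cal N}''_{n,R}$ like ${\cal N}_{n,R}$, with $r''=r'-\fs$ derivatives. Cover $B(0,R)$ by $O(2^{n\fs})$ boxes of size $O(2^{-n})$. On each box, expand $\psi$ and the $c_v$ in Fourier series. If $r''-r$ is large, these series converge absolutely in the norm with $r$ derivatives, with coefficients bounded by a fixed summable sequence. Hence
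$$\|{\cal N}''_{n,R}(T^\tau_n)\|_{L^p}\lesssim2^{n\fs/p}\|T^\tau_n\|_{n,p}.$$
By (\ref{eq:all}), the quantity $\sup_n2^{n(|\tau|-\delta/4)}{\cal N}''_{n,R}(T^\tau_n)$ is bounded in $L^p$ for all large $p$. By the Arzel\`a--Ascoli theorem, a set on which these quantities are bounded for every $R$ is relatively compact in $\fE$. \eop

{\bf Proof of Theorem \ref{th:model}.} Let ${\bf T}$ be a subsequential limit in law of either family. Take it jointly with $W$ for the second family, and jointly with $\zeta$ for the first in case (N1). We determine ${\bf T}^\tau$ by induction on $\#\tau$. It suffices to do so on smooth $c$ and $\psi$.

Trees of type 0 are deterministic. They do not depend on $\eps$ or on the family. Trees of type 1 tend to $0$ by Theorem \ref{th:bounds}.

For type 2 we claim that
$${\bf T}_m^\tau[c]=W_\tau\prod_vc_v .$$
For the first family this is Theorem \ref{th:clt}, and it defines $W$ on the limiting probability space. In the second family all trees of type 1 vanish, by induction from (\ref{eq:rec}) and (\ref{eq:ct}). A critical tree then equals $(\rho_\eps*W_\tau)\prod_vc_v$, and the claim follows.

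Let $\tau$ have type 3. For fixed $n<N$, formula (\ref{eq:rec}) expresses $D_n^\tau$ as a continuous function of the proper subtrees. So $D^\tau_n$ converges jointly to the same function ${\bf D}_n^\tau$ of their limits. By Lemma \ref{lem:tight}, $\E D_n^\tau$ converges as well. So does $\Loc\,\E D_n^\tau$, whose coefficients are determined by finitely many tested values of $\E D_n^\tau$.

Since $|\tau|>-\fs/2$, the $n$-th terms of the first two sums in (\ref{eq:main}) decay geometrically in $L^2$, uniformly in $N$; see (\ref{eq:sum}). Truncate these sums, pass to the limit, and remove the truncation by Fatou's lemma. This gives
$${\bf T}_m^\tau=\sum_{n\ge m}\big({\bf D}_n^\tau-\E{\bf D}_n^\tau\big)+\sum_{n\ge m}(1-\Loc)\E{\bf D}_n^\tau-\sum_{n<m}\Loc\,\E{\bf D}_n^\tau ,$$
with convergence in $L^2$ after testing. By the induction hypothesis, the right-hand side is a function of $W$ that depends neither on the family nor on the subsequence.

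Thus ${\bf T}={\bf T}(W)$ for every subsequential limit, and both families converge in law. The second family converges jointly with $W$ to a function of $W$, which implies convergence in probability. \eop

{\bf Proof of Theorem A.} Apply Proposition \ref{prop:det} to ${\bf T}(W)$. In general let $\Lambda=(-\lambda_*,\lambda_*)$, where $\lambda_*$ is given by part (i) of the proposition for the bound $\|{\bf T}(W)\|_R+1$. In the causal case let $\Lambda$ be the set of all $\lambda$ admitting a solution. This set is open by part (ii), and contains $0$ by part (i). Let $u_\lambda$ be the associated solution. This gives (iv).

For each $\lambda\in\Lambda$, the solution exists and is continuous on a neighbourhood of ${\bf T}(W)$ in $\fE_0$. By part (iii) of the proposition, it is a smooth solution of (\ref{eq:ren}) or (\ref{eq:white}) when the trees belong to the first or second family. Statement (i) now follows from Theorem \ref{th:model}. Statements (ii) and (iii) follow from the same theorem and Skorokhod's representation theorem, which applies because tight laws have separable support. \eop

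We close with two applications. In both, the noise is of kind (N1) and $\chi\in C_c^\infty$.

\medskip

{\bf The $\Phi^4_d$ equation, $d\le3$.} Take the heat kernel, $\fs=d+2$, $f_{1,0}=-\chi u^3$, $f_{1,1}=\chi$, and
$$\alpha=-2-\fs/6=-(d+14)/6 .$$
Since $\fs<6$, hypothesis (S) holds with $a=\fs/6+\delta$ and $\delta$ small. Noises are leaves. A tree with $m\ge1$ cubic vertices has $j\le2m+1$ noises, and its degree is
$$2(m-1)-j\fs/6\ \ge\ -\fs/2+(m-1)(2-\fs/3).$$
So (V) holds, and the only critical tree is a root with three noise leaves. Omitting the counterterms, Theorem A states that for every $\beta<\alpha$ the solutions of
$$(\partial_t-\Delta)u=\lambda\chi\,(-u^3+\eps^{\alpha-\beta}\rho_\eps*\zeta)$$
converge in law, for $\lambda\in\Lambda$, to the solution of
$$(\partial_t-\Delta)u=-\lambda\chi u^3-\lambda^4\chi^4W .$$

To compute $\Sigma$, put $G^L=\sum_{n>-L}2^{n(\fs-2)}g(2^n\cdot)$ and $\Xi_L=G^L*\eta$. Then $X_L$ is the Wick cube of $\Xi_L$ plus a local linear functional of $\eta$. The linear part does not contribute to (\ref{eq:Sigma}), because the spectral density $S_\eta$ of $\eta$ vanishes at $0$. Hence
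$$\Sigma_L=6\int\big(\E\,\Xi_L(0)\Xi_L(x)\big)^3dx .$$
The spectral densities $|\widehat{G^L}|^2S_\eta$ converge pointwise to $S=|\hat G|^2S_\eta$, where $G$ is now the full heat kernel. They are bounded by $C|k|^{-4}S_\eta(k)$, which lies in $L^{3/2}$ because $\beta<\alpha$. By Young's inequality and dominated convergence,
$$\Sigma=6(2\pi)^{-2(d+1)}\iint S(k)S(k')S(k+k')\,dk\,dk'>0 .$$

\medskip

{\bf The generalized Anderson equation on $\R^3$.} Consider $-\Delta u=\lambda\chi f(u)\xi$, with $f$ smooth and $\alpha=-7/4$. Hypothesis (S) holds with $a=0$ and $\delta=1/4$. A tree with $m$ vertices has degree $m/4-2$. So (V) holds, and the critical tree is the one with two vertices. The limit is the renormalized equation
$$-\Delta u=\lambda^2\chi^2f(u)f'(u)\,W .$$
Here $X_L$ is the centred product $\eta\,(G^L*\eta)$. Wick's formula and dominated convergence give
$$\Sigma=2(2\pi)^{-3}\int|k|^{-4}S_\eta(k)^2\,dk>0 ,$$
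and the integral is finite because $\beta<-7/4$.

\section{Appendix}

This appendix is deterministic, and all norms use $r'$ derivatives. For a distribution $Y$, let
$$\|Y\|_{-n}=\sup_x\sup_{\psi\in{\cal B}_n(x)}|\la Y,\psi\ra| .$$
By (\ref{eq:split}) and (K), for $m\le n$,
\begin{equation}\label{eq:facts}
\begin{gathered}
\|Y\|_{-m}\lesssim\|Y\|_{-n},\qquad\|G_{l,n+1}*Y\|_n\lesssim2^{-n\sigma_l}\|Y\|_{-n},\\
\|G_{l,>n}*Y\|_{-n}\lesssim2^{-n\sigma_l}\|Y\|_{-n}.
\end{gathered}
\end{equation}
The norm of ${\cal C}^{-a}$ is $\max_l\sup_{n\ge0}2^{-na_l}\|u_l\|_{-n}$. We use the normalized norms
$$|\varphi|_n=\max_l2^{-na_l}\|\varphi_l\|_n,\qquad|Y|_{-n}=\max_l2^{-n(\sigma_l+a_l)}\|Y_l\|_{-n}.$$
By (S), $F_n(\varphi)$ is supported in a fixed compact set. All unknowns below, other than $w$, are also supported in a fixed compact set. Only one seminorm $\|T\|_R$ is therefore involved.

\begin{Definition}\label{def:sol}
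Let $T\in\fE_0$ and $\lambda\in\R$. We call $u=w+G*\cF$ a {\em solution} if $\cF$ is a compactly supported distribution such that
$$\varphi_n=w+G_{\le n}*\cF\qquad\text{and}\qquad Z_n=\cF-F_n(\varphi_n)$$
satisfy $\sup_n|\varphi_n|_n<\infty$ and $\sup_n2^{n\omega}|Z_n|_{-n}<\infty$.
\end{Definition}

\begin{Proposition}\label{prop:det}
(i) Given a bound on $\|T\|_R$, there is $\lambda_*>0$ such that for $|\lambda|<\lambda_*$ there is a solution $u\in{\cal C}^{-a}$, depending continuously on $T\in\fE_0$.

(ii) In the causal case there is at most one solution for each $(T,\lambda)$. The set of pairs admitting a solution is open in $\fE_0\times\R$, and $u$ is continuous on this set.

(iii) If $T$ belongs to one of the two families of Section 1, these solutions are smooth and satisfy (\ref{eq:ren}) or (\ref{eq:white}) respectively.
\end{Proposition}

{\bf Proof.} {\em The fixed point equation.} Put
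$$R_m(\varphi,Z)=F_{m+1}\big(\varphi+G_{m+1}*(F_m(\varphi)+Z)\big)-F_m(\varphi).$$
Fix $n_1\ge0$. On sequences $(\varphi_n,Z_n)_{n\ge n_1}$, consider the map $\Psi$ defined by
\begin{align*}
\varphi_n'&=w+G_{\le n_1}*\big(F_{n_1}(\varphi_{n_1})+Z_{n_1}\big)+\sum_{n_1\le m<n}G_{m+1}*\big(F_m(\varphi_m)+Z_m\big),\\
Z_n'&=\sum_{m\ge n}R_m(\varphi_m,Z_m).
\end{align*}
We use the norm
$$\sup_n|\varphi_n|_n+M\sup_n2^{n\omega}|Z_n|_{-n},$$
with $M\ge1$ to be chosen.

Solutions correspond to fixed points of $\Psi$. Indeed, a solution satisfies $Z_n-Z_{n+1}=R_n(\varphi_n,Z_n)$ and $Z_n\to0$. Conversely, at a fixed point $F_n(\varphi_n)+Z_n$ does not depend on $n$, and we take it as $\cF$. Since $u=\varphi_n+G_{>n}*\cF$, the bounds (\ref{eq:facts}) show that $u\in{\cal C}^{-a}$ depends continuously on $T$, $\lambda$ and the fixed point.

\smallskip
{\em Estimates.} Put $\vartheta_n=\lambda2^{-n\delta/2}$. If $|\varphi|_n$ is bounded, then (S) gives $\|\Upsilon_v(\varphi)\|_n\lesssim2^{ne_v}$, with $e_v$ as in (\ref{eq:ev}). The derivatives in $\varphi$, taken in directions bounded in $|\cdot|_n$, obey the same estimate. By (\ref{eq:count}) and Definition \ref{def:E},
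$$F_n(\varphi)=\sum_{i=1}^K\vartheta_n^i\,F_n^{(i)}(\varphi).$$
Here each $F_n^{(i)}$ is a smooth function of $(\varphi,T)$, from the norm $|\cdot|_n$ to the norm $|\cdot|_{-n}$. Its derivatives are bounded on bounded sets, uniformly in $n$. Call such maps {\em regular}.

By Lemma \ref{lem:rec}, $R_n(\varphi,0)$ vanishes up to order $K$ in $\vartheta_n$. Taylor's formula with integral remainder, in $\vartheta_n$ and in $Z$, gives
\begin{equation}\label{eq:R}
R_n(\varphi,Z)=\vartheta_n\,A_n(\varphi,Z)[Z]+\vartheta_n^{K+1}A_n'(\varphi).
\end{equation}
Here $A_n$ and $A_n'$ are regular, also as functions of $\vartheta_n$, and $A_n$ is linear in the bracketed argument. Formula (\ref{eq:R}) extends $\Psi$ to a map which is smooth in all its arguments, including $T\in\fE$.

Since $K\delta/2\ge\omega$, the norm $|R_m|_{-m}$ is $O(|\vartheta_m|2^{-m\omega})$ on bounded sets, and so is the Lipschitz constant of $R_m$. Since $\omega>\sigma_l+a_l$, we may sum over $m\ge n$ using (\ref{eq:facts}). Thus the $Z$-component of $\Psi$ has size and Lipschitz constant $O(|\vartheta_{n_1}|)$.

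In the $\varphi$-component, the $m$-th term of the sum is $O(|\vartheta_m|+|Z_m|_{-m})$ in the norm $|\cdot|_n$, because $a_l\ge0$. The corresponding bound holds for differences.

\smallskip
{\em Proof of (i).} Take $n_1=0$. The term containing $G_0$ is estimated like the others. Choose $M$ large, so that the contribution of $Z$ to $\varphi'$ has Lipschitz constant at most $1/4$. Then choose $\lambda_*$ small. The map $\Psi$ is a contraction on the unit ball centred at $(w,0)$, and sends it into the ball of radius $1/2$. Its fixed point depends continuously on $T$.

\smallskip
{\em Proof of (ii).} Take $M=1$, and fix a bounded set of unknowns and of parameters $(T,\lambda)$. Measure differences in weighted norms, in which the quantity at the point $x$ is multiplied by $\exp(-2^{n_1s_1}x_1)$. On balls of radius $O(2^{-n_1})$ this weight varies by a bounded factor. Apart from convolution with $G_{\le n_1}$, all the operations in $\Psi$ are local at that scale. The Lipschitz estimates above therefore remain true, uniformly in $n_1$.

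Let $m\le n_1$. By causality and smoothness, for every $q$,
$$|\partial^kG_{l,m}(z)|\lesssim2^{m(\fs-\sigma_l+|k|)}(2^{ms_1}z_1)_+^q .$$
Split the support of $G_{l,m}$ into boxes of size $2^{-n_1}$. There are $O(2^{(n_1-m)\fs})$ boxes on which $z_1$ is close to $i\,2^{-n_1s_1}$, and the weight contributes $O(e^{-i})$ on each of them. Sum over $i$, and take $q\ge\sigma_l+1$. In the weighted norms we get
$$\|G_{l,m}*Y\|_{n_1}\lesssim2^{-m\sigma_l}2^{-(n_1-m)s_1q}\|Y\|_{-n_1}\le2^{-n_1\sigma_l}2^{-(n_1-m)}\|Y\|_{-n_1}.$$
Hence $G_{\le n_1}$ obeys the same bound as $G_{n_1+1}$ in (\ref{eq:facts}). The Lipschitz constant of $\Psi$ on the bounded set is thus $O(|\vartheta_{n_1}|+2^{-n_1\omega})$, which is at most $1/2$ for large $n_1$. This proves uniqueness.

For fixed $n_1$ the weighted and unweighted norms are equivalent, because the supports are compact. Given a solution, take a weighted ball around it which lies in the unweighted unit ball around it. For all nearby $(T,\lambda)$, the map $\Psi$ is a contraction of this ball into itself. This proves openness and continuity.

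\smallskip
{\em Proof of (iii).} Fix $\eps$ and a sample of the noise. Translate the noise, $w$ and the $x$-dependence of $f$ by a small vector $y$. The translated family depends smoothly on $y$ in $\fE$. Indeed, the derivatives in $y$ fall on the smooth noises, and Step 3 of the proof of Theorem \ref{th:bounds} applies pathwise, with constants depending on $\eps$ and the sample.

By the implicit function theorem, the fixed point is a smooth function of $y$. By uniqueness of the fixed point of the contraction, it is the translate of the original one. So all derivatives of $\cF$ have finite norm $\|\cdot\|_{-0}$, which means that $\cF$ is smooth.

It follows that $\varphi_n\to u$ in $C^\infty$, and hence $T_n^\tau[\Upsilon(\varphi_n)]\to B^\tau[\Upsilon(u)]$. Also $Z_n\to0$ as distributions. Letting $n\to\infty$ in $\cF=F_n(\varphi_n)+Z_n$ gives $\cF_l=\sum^{(l)}_\tau\lambda_\tau B^\tau[\Upsilon(u)]$. This is (\ref{eq:ren}) or (\ref{eq:white}). \eop

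\end{document}
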